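# Which self-similar random fields are Wiener–Itô series?

Claude

*Autonomous unpublished manuscript*

**Abstract.** The limits in the non-central limit theorems of Dobrushin, Major and Taqqu are multiple Wiener–Itô integrals with homogeneous kernels. We determine which self-similar stationary random fields are series of such integrals in a white noise. They are exactly the fields that satisfy a mixing condition on the hyperbolic space of positions and scales. We prove that the magnetization field of the critical planar Ising model has such an expansion and that the Kesten–Spitzer process does not. We also show that vector valued and scalar white noise are isomorphic under translations and dilations. Finally, the limits in vector valued non-central limit theorems are dense among all long-range dependent self-similar fields of finite variance.

## 1. Introduction

### 1.1 The problem

Let $G$ be the group of maps $g=(b,a):x\mapsto b+ax$ of $\mathbb R^\nu$, with $a>0$, and let $e$ be its identity. Given $\Delta\in\mathbb R$, put
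$$\varphi_g(x)=a^{\Delta-\nu}\varphi\big((x-b)/a\big),\qquad \Phi^g(\varphi)=\Phi(\varphi_g).$$
A random tempered distribution $\Phi$ is *self-similar of dimension* $\Delta$ if $\Phi^g$ has the law of $\Phi$ for all $g\in G$. Stationarity is thus part of the definition. Such fields arise as limits of the normalized sums
$$N^{\Delta-\nu}\sum_{x\in\mathbb Z^\nu}\varphi(x/N)\,Y(x)\tag{1}$$
of stationary lattice fields $Y$. Long-range dependence corresponds to $0<\Delta<\nu/2$.

Dobrushin [D] constructed the following self-similar fields. Let $Z$ be the random spectral measure of white noise, and let $\hat\varphi(p)=\int e^{ip\cdot x}\varphi(x)\,dx$. Put
$$\Phi(\varphi)=\sum_{n\ge1}\int\hat\varphi(p_1+\dots+p_n)\,k_n(p_1,\dots,p_n)\,Z(dp_1)\cdots Z(dp_n),\tag{2}$$
where the series converges in $L^2$ and
$$k_n(-p)=\overline{k_n(p)},\qquad k_n(ap)=a^{\Delta-n\nu/2}k_n(p)\quad(a>0).\tag{3}$$
We call a field with the law of such a series a *Dobrushin field*.

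Dobrushin allows any homogeneous spectral measure in place of Lebesgue measure. An absolutely continuous one can be absorbed into the kernels, so for $\nu=1$ this is his whole class. We do not treat the singular spectral measures that exist for $\nu\ge2$.

Our question is which self-similar fields are Dobrushin fields.

### 1.2 Previous work

Dobrushin [D] classified the Gaussian self-similar fields. Dobrushin–Major [DM] and Taqqu [T] showed that single terms of (2) arise as limits for non-linear functionals of Gaussian fields. Further families of kernels were studied by Mori–Oodaira [MO] and Bai–Taqqu [BT]. Vector valued Gaussian fields were treated by Sánchez de Naranjo [SN], Arcones [A] and Major [M3], and Hilbert space valued ones recently in [DRZ].

These works start from Gaussian noise. They do not decide whether a self-similar field given by another construction has the form (2). Major describes the classification of self-similar fields as "a very hard problem, and we have only partial results" [M2]. Two test cases stand out.

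* **Critical lattice models**, which motivated the theory. Camia–Garban–Newman [CGN1] constructed the planar Ising field. Alcalde López–Heeney–Lis [AHL] recently represented it, in a Jordan domain, as a function of a Gaussian free field and independent coin flips. This does not give an expansion (2).
* **The Kesten–Spitzer process** [KS]. In the closing comments of [M1], Major remarks that it seems to lie outside Dobrushin's class, but that equality in law with a member of the class has not been excluded.

To our knowledge both cases were open, and no general criterion was known.

### 1.3 Results

A *system* is a standard probability space $X$ with a Borel measure preserving right action $x\mapsto x^g$ of $G$. One should think of $x^g$ as $x$ seen at position $b$ and scale $a$. A *factor map* is a measure preserving map $F$ between systems such that $F(x^g)=F(x)^g$ a.s. for each $g$. An *isomorphism* is an a.s. invertible factor map.

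Every self-similar field is a system. We use two further examples.

* The vector $\xi^{(d)}$ of $d$ independent white noises on $\mathbb R^\nu$, for $1\le d\le\infty$. Here $\Delta=\nu/2$.
* The Poisson process $\Pi=\{(g_i,t_i,v_i)\}$ on $G\times(0,\infty)\times[0,1]$ with intensity $dg\,dt\,dv$. Here $dg=a^{-\nu-1}db\,da$ is left Haar measure, and $\Pi^h=\{(h^{-1}g_i,t_i,v_i)\}$.

Give $G$ the left invariant hyperbolic metric $(|db|^2+da^2)/a^2$, with balls $B(g,r)$.

**Definition.** A system $X$ *decouples* if, for every measurable $u:X\to[0,1]$ and $\varepsilon>0$, there is an $R$ with the following property. Whenever $S_1,\dots,S_m\subset G$ are finite sets at mutual distances greater than $R$, a sample $x$ of $X$ can be coupled with mutually independent samples $x_1,\dots,x_m$ so that
$$\mathbb E|u(x^g)-u(x_i^g)|\le\varepsilon\qquad\text{for all } i \text{ and all } g\in S_i .$$

This condition involves only the law of the field.

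**Theorem A (characterization).** *For a system $X$ the following are equivalent.*

1. *$X$ decouples.*
2. *$X$ is a factor of scalar white noise $\xi^{(1)}$.*
3. *$X$ is a factor of $\Pi$ or of some $\xi^{(d)}$.*

*If $X$ is a self-similar field with finite variance and $\Delta>0$, these conditions hold if and only if $X$ is a Dobrushin field.*

*Moreover, the systems $\xi^{(d)}$, $1\le d\le\infty$, are all isomorphic.*

For example, planar Brownian motion is an invertible function of linear Brownian motion, by a map that commutes with Brownian scaling and with time shifts of increments. Every symmetric stable Lévy motion is a factor of $\Pi$ through its jumps, so it too is an equivariant function of Brownian motion. The limit fields of [M3] are series in a single scalar noise whenever their limiting spectral measure is absolutely continuous, as it always is for $\nu=1$.

**Theorem B (Ising).** *The magnetization field of the critical Ising model on $\mathbb Z^2$ is a Dobrushin field with $\Delta=1/8$. Infinitely many of its kernels are non-zero.*

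Section 4 proves the representation in every dimension, assuming that the scaling limit exists and that a hyperscaling bound holds. Both assumptions are theorems in the plane.

**Theorem C (Kesten–Spitzer).** *The derivative of the Kesten–Spitzer process is not a Dobrushin field. Hence it is not a factor of $\Pi$ or of any $\xi^{(d)}$.*

**Theorem D (density).** *Let $\Phi$ be any self-similar field with finite variance and $0<\Delta<\nu/2$. There are Dobrushin fields $\Phi_m$ of dimension $\Delta$, each with finitely many non-zero kernels, such that:*

1. *the finite dimensional distributions and covariances of $\Phi_m$ converge to those of $\Phi$;*
2. *each $\Phi_m$ is the limit in law of (1) for $Y(x)=P(X_1(x),\dots,X_d(x))$, where $P$ is a polynomial and $(X_1,\dots,X_d)$ is a stationary Gaussian field.*

The coordinates $X_j$ have different memory exponents, as in [SN].

**Methods.** Theorem A is an analogue of Ornstein's characterization of Bernoulli processes. Decoupling is modelled on the almost block independence of Shields [Sh], and the use of Baire category on joinings goes back to Burton–Rothstein [BR]. The entropy theory of Ornstein–Weiss [OW] concerns unimodular groups, and $G$ is not unimodular. We replace entropy by a coupling form of the central limit theorem for quadratic functionals (Lemma 6). The proof gives no formula for the kernels.

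## 2. Preliminaries

### 2.1 Couplings

The couplings $\lambda$ of two standard probability spaces form a compact, convex, metrizable set. Its topology is generated by the maps $\lambda\mapsto\mathbb E_\lambda u(x)v(y)$ with $u,v\in L^2$. The quantity $\mathbb E_\lambda\rho(u(x),v(y))$ is continuous in $\lambda$ for measurable real $u,v$ and bounded continuous $\rho$.

A *joining* of two systems is a $G$-invariant coupling. Two joinings with a common marginal can be *glued*, by making them conditionally independent over that marginal. We use two more standard facts.

**(F1)** Let $x_n,x_n'$ all have the same law. Suppose $u(x_n)-u(x_n')\to0$ in probability for each $u$ in a countable family generating the $\sigma$-field. Then this holds for every measurable $u$. Indeed, every limit coupling is diagonal.

**(F2)** A non-empty, closed, convex, $G$-invariant set of couplings of two systems contains a joining. This is the fixed point property of the solvable, hence amenable, group $G$.

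### 2.2 White noise on the group

Let $\omega$ be white noise on $(G,dg)$, with $\omega^h(f)=\omega(f(h^{-1}\cdot))$. Let $\mathcal H=L^2(\mathbb R^\nu)$, with the representation $\pi(g)f=a^{-\nu/2}f\circ g^{-1}$.

**Lemma 1.** *$\omega$ is isomorphic to $\xi^{(\infty)}$. In particular, countably many independent copies of $\omega$ form a system isomorphic to $\omega$.*

*Proof.* For $f\in L^2(G)$, take the unitary Fourier transform $\hat f(p,a)$ in $b$, and put
$$\tilde f(p,r)=|p|^{\nu/2}\hat f(p,r/|p|).$$
This identifies the real Hilbert space $L^2(G)$ with $\mathcal H\otimes L^2(r^{-\nu-1}dr)$. Left translation by $(b,a)$ becomes $\tilde f\mapsto e^{ib\cdot p}a^{\nu/2}\tilde f(ap,r)$, which is $\pi\otimes I$. Equivalent orthogonal representations give isomorphic Gaussian systems. ∎

**Lemma 2.** *$\Pi$ is a factor of $\omega$.*

*Proof.* By Lemma 1 we may use two independent copies $\omega_1,\omega_2$. Take a smooth $\chi$ of unit $L^2$ norm supported in $B(e,1/3)$. Define continuous Gaussian fields $Y_j(g)=\omega_j(\chi(g^{-1}\cdot))$. Let $\mathcal C$ be the set of $g$ such that $Y_1(g)>Y_1(g')$ for every $g'\ne g$ at distance at most $1$ from $g$. Distinct points of $\mathcal C$ are more than $1$ apart.

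We show that $\mathcal C\neq\emptyset$ a.s. Since $G$ has no non-trivial compact subgroup, distinct translates of $\chi$ are different. Hence $\operatorname{Var}(Y_1(g)-Y_1(g'))>0$ for $g\ne g'$. A continuous Gaussian field with this property a.s. has a unique maximizer on a given compact set [KP, Lemma 2.6].

The variable $Y_1(e)$ is independent of $Y_1$ on $\bar B(e,2)\setminus B(e,1)$. So with positive probability the maximizer on $\bar B(e,2)$ lies in $B(e,1)$, and it then belongs to $\mathcal C$. Independent trials in distant balls show that $\mathcal C\ne\emptyset$ a.s.

Given $\omega_1$, the variables $Y_2(g)$, $g\in\mathcal C$, are independent standard normals. Use a fixed Borel map to turn $Y_2(g)$ into a copy of $\Pi$. Translate this copy by $g$ and keep the points lying over the Voronoi cell of $g$. The cells partition $G$ up to a null set, so the union is a copy of $\Pi$. The construction is equivariant. ∎

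### 2.3 Random tilings

Put
$$A_n=\{(b,a):|\log a|\le n,\ |b|\le e^{2n}a\}.$$
For $h\in G$, let $i(h)$ be the index with the least $t_i$ among the points of $\Pi$ with $g_i\in hA_n$. The *tiles* are the sets $T_i=\{h:i(h)=i\}$. They depend equivariantly on the pairs $(g_i,t_i)$ and do not depend on the marks $v_i$.

**Lemma 3.** *For compact $C\subset G$, the probability that $hC$ lies in one tile does not depend on $h$, and it tends to $1$ as $n\to\infty$.*

*Proof.* Invariance reduces the claim to $h=e$. Consider the point with least $t_i$ over $\bigcup_{c\in C}cA_n$. If it lies over $\bigcap_{c\in C}cA_n$, then $C$ is in one tile.

In the coordinates $(\log a,b/a)$, Haar measure is Lebesgue measure and $A_n$ is a cylinder with radii $n$ and $e^{2n}$. Left multiplication by an element of $C\cup C^{-1}$ moves points of $A_n$ by $O(1)$ in the first coordinate and by $O(e^n)$ in the second. So the ratio of the measures of the intersection and the union tends to $1$. ∎

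Given a system $X$, fix a Borel map $\theta:[0,1]\to X$ that carries Lebesgue measure to the law of $X$. Put $x_i=\theta(v_i)^{g_i^{-1}}$. Given all $(g_i,t_i)$, the $x_i$ are independent samples of $X$. The function $y(\Pi)=x_{i(e)}$ satisfies
$$y(\Pi^h)=(x_{i(h)})^h.\tag{4}$$

## 3. Proof of Theorem A

The main implication is that a decoupling system is a factor of scalar noise. Lemma 4 gives an approximate coding of such a system by $\omega$. Lemmas 5 and 6 transfer that coding to a prescribed noise. A category argument then makes it exact.

### 3.1 Approximate coding

**Lemma 4.** *Suppose $X$ decouples. For each measurable $u:X\to[0,1]$ and $\varepsilon>0$, there are a joining of $X$ with $\omega$ and a measurable $F$ with values in $[0,1]$ such that $\mathbb E|u(x)-F(\omega)|\le2\varepsilon$.*

*Proof.* By Lemma 2 and gluing, it suffices to prove this with $\Pi$ in place of $\omega$. Take $R$ from the definition of decoupling. Choose $n$ so that $\bar B(h,R)$ lies in one tile with probability at least $1-\varepsilon$. Put $F=u\circ y$.

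Fix a finite set $S\subset G$ and condition on all $(g_i,t_i)$. The sets
$$S_i=\{h\in S:\bar B(h,R)\subset T_i\}$$
are at mutual distances greater than $R$. Couple $x$ with the corresponding $x_i$ as in the definition. By (4), this gives a coupling of $X$ and $\Pi$ with
$$\mathbb E|u(x^h)-F(\Pi^h)|\le2\varepsilon\qquad(h\in S).$$
By compactness, some coupling satisfies this for all $h\in G$. The set of such couplings is closed, convex and invariant. Apply (F2). ∎

**Lemma 5.** *Let $\lambda$ be a joining of two copies of $\omega$, and let $\Pi$ be independent of $\omega$. There are equivariant maps $f_n$ such that $f_n(\omega,\Pi)$ is a white noise on $G$ and the law of $(\omega,f_n(\omega,\Pi))$ tends to $\lambda$.*

*Proof.* Choose a Borel map $\Psi$ such that $(\omega,\Psi(\omega,U))$ has law $\lambda$ when $U$ is an independent uniform variable. Use each mark $v_i$ to generate a white noise $\eta_i$ and an independent uniform variable $U_i$. With the tiles of §2.3, put
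$$\omega_i=1_{T_i}\omega+1_{T_i^c}\,\eta_i^{g_i^{-1}},\qquad \omega_i'=\Psi(\omega_i^{g_i},U_i)^{g_i^{-1}},\qquad f_n=\sum_i1_{T_i}\omega_i'.$$
Multiplication by an indicator is defined by Wiener integration, conditionally on the tiling. These formulas are equivariant.

Condition on all $(g_i,t_i)$. The tiles are disjoint, so the $\omega_i$ are independent white noises. Since $\lambda$ is invariant, the pairs $(\omega_i,\omega_i')$ are independent with law $\lambda$. Hence $f_n$ is a white noise.

If a compact set lies in one tile, the restriction of $(\omega,f_n)$ to it has the law prescribed by $\lambda$. Lemma 3 now gives the convergence. ∎

### 3.2 Extracting independent noise

The next lemma says that, after an arbitrarily small perturbation, a white noise contains infinitely many further white noises independent of it. They are read off from quadratic functionals of much finer scales.

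**Lemma 6.** *Let $\xi=\xi^{(d)}$, $\mathcal K=\mathcal H^{\oplus\infty}$ and $\varepsilon>0$. There are $\xi$-measurable variables $Q(k)$, $k\in\mathcal K$, and a joining of $\xi$ with a pair $(\xi',\zeta)$, with the following properties. The noises $\xi'$ and $\zeta$ are independent and have the laws of $\xi^{(d)}$ and $\xi^{(\infty)}$. For all $h\in\mathcal H^{\oplus d}$ and $k\in\mathcal K$,*
$$\|\xi'(h)-\xi(h)\|_2\le3\varepsilon\|h\|,\qquad\|\zeta(k)-Q(k)\|_2\le3\varepsilon\|k\|.\tag{5}$$

*Proof.* **Step 1: the quadratic functionals.** We construct an equivariant linear isometry $k\mapsto V_k$ from $\mathcal K$ into the symmetric Hilbert–Schmidt operators on $\mathcal H$ such that
$$\sum_j\|V_{k_j}h\|^2\le\varepsilon^2\|h\|^2\tag{6}$$
for an orthonormal basis $(k_j)$ of $\mathcal K$. In this step Fourier transforms are unitary.

For $M\ge2$ let
$$w_M(p,q)=c_M|p+q|^{-\nu/2}\,1\{M|p+q|\le|p-q|<2M|p+q|\}.$$
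Choose $c_M$ so that $\int w_M(p,s-p)^2dp=1$ for all $s\ne0$. Then $c_M^2=CM^{-\nu}$.

For $k\in\mathcal H$, let $V^M_k$ be the operator whose kernel has Fourier transform $\hat k(p+q)w_M(p,q)$. This kernel is real and symmetric, and its $L^2$ norm is $\|k\|$. The map $k\mapsto V_k^M$ is equivariant because $w_M$ is homogeneous of degree $-\nu/2$.

The squared Hilbert–Schmidt norm of $k\mapsto V^M_kh$ is $\iint w_M(p,q)^2|\hat h(p)|^2\,dq\,dp$. On the support of $w_M$,
$$\frac{2|p|}{2M+1}\le|p+q|\le\frac{2|p|}{M-1}.$$
The ratio of these bounds is at most $5$, so $\int w_M(p,q)^2dq\le CM^{-\nu}$.

For $k=(k^1,k^2,\dots)\in\mathcal K$, put $V_k=\sum_{l\ge1}V^{2^lM}_{k^l}$. The summands have disjoint Fourier supports, so this is an isometry. For large $M$ it satisfies (6).

Let $V_k$ act on the first summand of $\mathcal H^{\oplus d}$. Put $Q(k)=2^{-1/2}I_2(V_k)$, where $I_2$ is the double Wiener–Itô integral with respect to $\xi$.

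**Step 2: a finite dimensional coupling.** We adapt the Stein kernel bound of Ledoux–Nourdin–Peccati [LNP]. Let $(h_j)$ be an orthonormal basis of $\mathcal H^{\oplus d}$, and put
$$F=(\xi(h_1),\dots,\xi(h_m),Q(k_1),\dots,Q(k_m)).$$
The Malliavin derivatives of the coordinates are $h_j$ and $\sqrt2\,V_{k_j}\xi$, where $V_k\xi=\sum_l\xi(V_kh_l)h_l$. Gaussian integration by parts gives
$$\mathbb E[F_\alpha\phi(F)]=\sum_\beta\mathbb E[\tau_{\alpha\beta}\,\partial_\beta\phi(F)]\qquad(\phi\in C_c^\infty).$$
Indexing the coordinates by basis vectors, the entries are
$$\tau_{hh'}=\langle h,h'\rangle,\quad\tau_{hk}=\sqrt2\,\xi(V_kh),\quad\tau_{kh}=2^{-1/2}\xi(V_kh),\quad\tau_{kk'}=\langle V_k\xi,V_{k'}\xi\rangle .$$

The rows of the block $(\tau_{kh})$ are not small. However, only the symmetric part of $\tau$ will matter, so we move this block across the diagonal. Define
$$A_{hh'}=A_{kh}=0,\qquad A_{hk}=\tfrac3{\sqrt2}\,\xi(V_kh),\qquad A_{kk'}=\tau_{kk'}-\langle k,k'\rangle .$$
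Then $A$ and $\tau-I$ have the same symmetric part. By (6), for any $h$ and $k$ in the spans of the first $m$ basis vectors,
$$\sum_j\mathbb EA_{hk_j}^2\le\tfrac92\varepsilon^2\|h\|^2,\qquad\sum_j\mathbb EA_{kk_j}^2\le2\sum_j\|V_{k_j}V_k\|_{HS}^2\le2\varepsilon^2\|k\|^2.\tag{7}$$

Let $N$ be an independent standard normal vector in $\mathbb R^{2m}$. Put $X_t=F\cos t+N\sin t$ for $0\le t\le\pi/2$. Integration by parts in $F$ and in $N$ gives
$$\frac d{dt}\mathbb E\phi(X_t)=-\sin t\cos t\;\mathbb E\sum_{\alpha,\beta}A_{\alpha\beta}\,\partial_{\alpha\beta}\phi(X_t)=-\cos t\;\mathbb E\langle AN,\nabla\phi(X_t)\rangle .$$
So the laws of $X_t$ solve the continuity equation with the square integrable velocity field
$$v_t(x)=-\cos t\;\mathbb E[AN\mid X_t=x].$$

By the superposition principle [AGS, Theorem 8.2.1], there is a random absolutely continuous curve $\gamma$ with $\dot\gamma_t=v_t(\gamma_t)$ such that $\gamma_t$ has the law of $X_t$. For every vector $z$,
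$$\|\langle z,\gamma_{\pi/2}-\gamma_0\rangle\|_2\le\int_0^{\pi/2}\cos t\;\|\langle z,AN\rangle\|_2\,dt=\big(\mathbb E|A^Tz|^2\big)^{1/2}.$$
Extend $(\gamma_0,\gamma_{\pi/2})$ to a coupling of $\xi$ with $(\xi',\zeta)$ by conditional sampling. By (7), it satisfies (5) on the spans of the first $m$ basis vectors.

**Step 3: invariance.** Let $m\to\infty$. By compactness, some coupling satisfies (5) for all $h$ and $k$. The set of such couplings is closed and convex. It is invariant because $V$ is equivariant. Apply (F2). ∎

### 3.3 Exact coding

**Proposition 7.** *Suppose $X$ decouples, and let $\xi=\xi^{(d)}$. In the compact space $J$ of joinings of $\xi$ and $X$, those under which $x$ is a function of $\xi$ form a dense $G_\delta$.*

*Proof.* Fix a Borel injection $u:X\to[0,1]$. Put
$$\operatorname{err}(\lambda)=\inf_F\mathbb E_\lambda|u(x)-F(\xi)|,$$
where $F$ ranges over bounded measurable functions. This is upper semicontinuous, and it vanishes exactly when $x$ is a function of $\xi$. By Baire's theorem, it suffices to show that $\{\operatorname{err}<\varepsilon\}$ is dense for each $\varepsilon>0$.

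Fix $\lambda\in J$ and $0<\delta<\varepsilon$. Fix finitely many test quantities
$$\mathbb E\,v(\xi)\phi(u(x)),\tag{8}$$
with $|v|\le1$ and $\phi$ a $1$-Lipschitz function on $[0,1]$. Such quantities generate the topology of $J$. We find a joining with $\operatorname{err}<\varepsilon$ that changes each of them by at most $4\delta$.

Lemma 4 gives a joining $\kappa$ of $X$ with a white noise $\omega'$ on $G$, and a function $F$, such that $\mathbb E_\kappa|u(x)-F(\omega')|\le\delta$. Glue $\lambda$ and $\kappa$ to obtain a joining $(\xi,x,\omega')$.

By Lemma 1, $\xi$ together with an independent copy of $\xi^{(\infty)}$ is a copy of $\omega$. Apply Lemma 5 to its joining with $\omega'$, and generate $\Pi$ from a further independent noise by Lemma 2. Collect all the auxiliary noises into one copy $\zeta$ of $\xi^{(\infty)}$, independent of $\xi$. We obtain an equivariant map $f$ such that $f(\xi,\zeta)$ is a white noise on $G$ and each of the numbers
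$$\mathbb E\,v(\xi)\,\phi\big(F(f(\xi,\zeta))\big)\tag{9}$$
is within $2\delta$ of the value of (8) under $\lambda$.

Now take joinings $(\xi,\xi_m',\zeta_m)$ and functionals $Q_m$ from Lemma 6, with parameter $1/m$. Put $\omega_m'=f(\xi_m',\zeta_m)$. This is exactly a white noise, so we can glue $\kappa$ to it and obtain a sample $x_m$ of $X$. Let $\lambda_m\in J$ be the law of $(\xi,x_m)$.

By (F1), $v(\xi)-v(\xi_m')\to0$ in probability. Hence the value of (8) under $\lambda_m$ is within $\delta+o(1)$ of (9).

Finally, approximate $F\circ f$ in $L^1$ by a Lipschitz function of finitely many coordinates $\xi_m'(h)$ and $\zeta_m(k)$. The approximation error does not depend on $m$. By (5), these coordinates can be replaced by $\xi(h)$ and $Q_m(k)$ at a cost that tends to zero. The result is a function of $\xi$. Therefore $\limsup_m\operatorname{err}(\lambda_m)\le\delta<\varepsilon$. ∎

### 3.4 Completion of the proof

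**1 implies 2.** Apply Proposition 7 with $d=1$. If $x=F(\xi)$ under an invariant coupling, then $F$ is a factor map.

**2 implies 3** trivially.

**3 implies 1.** By Lemmas 1 and 2, we can write $x=F(\omega)$ for a factor map $F$. Given $u$ and $\varepsilon$, choose $R$ so that $u\circ F$ is within $\varepsilon/2$ in $L^1$ of a function of the restriction of $\omega$ to $B(e,R/2)$.

Let $\omega_i$ equal $\omega$ on the open $R/2$-neighbourhood of $S_i$, and equal a fresh independent noise elsewhere. These neighbourhoods are disjoint, so the samples $x_i=F(\omega_i)$ are independent. For $g\in S_i$, the noises $\omega^g$ and $\omega_i^g$ agree on $B(e,R/2)$. Hence $\mathbb E|u(x^g)-u(x_i^g)|\le\varepsilon$.

**Isomorphism.** Both $\xi^{(d)}$ and $\xi^{(d')}$ decouple. Proposition 7, applied in both directions, gives two dense $G_\delta$ subsets of the same non-empty compact space. Any joining in their intersection is an isomorphism.

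**The series.** By (3), the series (2) is an equivariant function of white noise. Conversely, let $\Phi$ be a factor of $\xi^{(1)}$ with finite variance and $\Delta>0$. The following argument is that of [D].

The map $\varphi\mapsto\Phi(\varphi)$ is continuous into $L^2$, by the closed graph theorem. Stationarity gives $\mathbb E\Phi(\varphi)=c\int\varphi$, and scaling gives $c=0$.

Let $T_n\varphi$ be the symmetric spectral kernel of the $n$-th chaos component of $\Phi(\varphi)$, and write $s=p_1+\dots+p_n$. Translating $\varphi$ by $b$ multiplies $T_n\varphi$ by $e^{ib\cdot s}$. Hence
$$\hat\chi(s)\,T_n\varphi=T_n(\varphi*\chi)=\hat\varphi(s)\,T_n\chi .$$
Take $\chi$ Gaussian and put $k_n=T_n\chi/\hat\chi(s)$. This gives (2).

Equivariance under dilations gives $a^{n\nu/2}k_n(ap)=a^\Delta k_n(p)$ a.e. for each $a$. By Fubini's theorem, $k_n$ has a version that satisfies (3). ∎

## 4. The Ising field

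**Theorem 8.** *Let $\mu$ be a Gibbs state of the nearest neighbour ferromagnetic Ising model on $\mathbb Z^\nu$ in zero field, and let $0<\Delta<\nu/2$. Assume:*

* **(H1)** *$\langle\sigma_0\rangle^+_{[-r,r]^\nu}\le Cr^{-\Delta}$ for all $r\geq1$.*
* **(H2)** *Along some sequence $N\to\infty$, the sums (1) with $Y=\sigma$ and $\varphi\in C_c^\infty$ converge in finite dimensional distributions to a self-similar field $\Phi$ of dimension $\Delta$.*

*Then $\Phi$ is a Dobrushin field.*

*Proof.* Condition on the spins outside two disjoint boxes centred at $x$ and $y$. The Markov property, monotonicity in boundary conditions and (H1) give
$$|\langle\sigma_x\sigma_y\rangle|\le C(1+|x-y|)^{-2\Delta}.\tag{10}$$
By Fatou's lemma, $\Phi$ has finite variance.

By Theorem A, we must show that $\Phi$ decouples. By (F1), it suffices to fix finitely many $\varphi\in C_c^\infty$ and to construct couplings with independent copies $\Phi_i$ in which
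$$\mathbb E\min\big(1,|\Phi(\varphi_g)-\Phi_i(\varphi_g)|\big),\qquad g\in S_i,$$
is small for each of them. The bound must depend only on $R$ and the test functions. We construct the couplings on the lattice. Constants below depend only on the model and the test functions.

**Sampling from coarse to fine.** Fix $S_1,\dots,S_m$, then a large $N$, then a much larger integer $K$. Choose $z$ uniformly in $\{0,\dots,2^K-1\}^\nu$. For $0\le k\le K$, let
$$\Gamma_k=\{x\in\mathbb Z^\nu:\ x_j\equiv z_j \bmod 2^k\text{ for some }j\}.$$
The components of $\mathbb Z^\nu\setminus\Gamma_k$ are cubes, which we call *$k$-cells*. A site of $\Gamma_k\setminus\Gamma_{k+1}$ has *level* $k$.

First sample the spins on $\Gamma_K$ from their law under $\mu$. Then visit the sites of each $K$-cell in order of decreasing level, and lexicographically within a level. Using independent uniform variables $U_x$, set $\sigma_x=1$ exactly when $U_x$ is at most the conditional probability of $\sigma_x=1$ given the spins already sampled. For every $z$, the result has law $\mu$.

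By the Markov property, the configuration in any cell $Q$ is a function of $(U_x)_{x\in Q}$ and of the spins on the outer boundary $\partial Q$. By the FKG inequality, this function is increasing in the boundary spins. For each fixed boundary condition it samples the corresponding Ising measure in $Q$.

**The independent copies.** Attach to a site $x$ of level $k$ the point $p(x)=(x/N,2^k/N)\in G$. Let $U_x^i=U_x$ if $p(x)$ is at distance less than $R/2$ from $S_i$. Otherwise let $U_x^i$ be a fresh uniform variable. Build $\sigma^i$ from $U^i$, using the same $z$ and a fresh sample on $\Gamma_K$.

Given $z$, the $\sigma^i$ are independent with law $\mu$. They are therefore also independent unconditionally.

**The error.** Fix $g=(b,a)\in S_i$ and put $\ell=Na$. The lattice approximation of $\Phi(\varphi_g)$ is
$$M(\sigma)=\ell^{\Delta-\nu}\sum_x\varphi\big((x-Nb)/\ell\big)\sigma_x .$$
Let $L$ be large. Choose $k_-$ and $k_+$ so that $2^{k_-}$ and $2^{k_+}$ are within a factor $2$ of $\ell/L$ and $L^2\ell$, respectively. For $N$ and $K$ large enough, $1\le k_-<k_+\le K$.

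Except with probability $C/L$, the cube of radius $L\ell$ about $Nb$ lies in a single $k_+$-cell $Q$. Fix a $z$ for which this holds.

For sites $x\in Q$ of level at least $k_-$, the points $g^{-1}p(x)$ lie in a compact subset of $G$ that depends only on $L$. So if $R\ge R(L)$, then $U_x^i=U_x$ at all these sites.

Let $\tilde\sigma$ be the configuration in $Q$ built from $U^i$ with boundary condition $\sigma|_{\partial Q}$. We compare it with $\sigma^i$ and with $\sigma$.

*Comparison with $\sigma^i$.* Both $\tilde\sigma$ and $\sigma^i$ lie between the configurations built from $U^i$ with minus and with plus boundary conditions. The support of the sum $M$ is at distance at least $L\ell/2$ from $\partial Q$. By (H1),
$$\mathbb E|M(\tilde\sigma)-M(\sigma^i)|\le C\ell^\Delta(L\ell)^{-\Delta}=CL^{-\Delta}.$$

*Comparison with $\sigma$.* The spins $\sigma|_{\partial Q}$ are independent of $(U_x^i)_{x\in Q}$. So $\tilde\sigma$ and $\sigma$ have the same law on $Q\cup\partial Q$. They agree on $\partial Q\cup(Q\cap\Gamma_{k_-})$.

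Let $\bar M$ be the conditional expectation of $M$ under $\mu$, given the spins on this last set. It takes the same value for $\sigma$ and $\tilde\sigma$. Given those spins, the $k_-$-cells in $Q$ are independent, and $O(L^\nu)$ of them contribute to $M$. Bound the expected conditional variance of each contribution by its second moment. Then (10) gives
$$\mathbb E(M-\bar M)^2\le CL^\nu\,\ell^{2\Delta-2\nu}(\ell/L)^{2\nu-2\Delta}=CL^{2\Delta-\nu}.$$

Combining the estimates,
$$\mathbb E\min\big(1,|M(\sigma)-M(\sigma^i)|\big)\le C\big(L^{-1}+L^{-\Delta}+L^{\Delta-\nu/2}\big).$$

Let $N\to\infty$ along a subsequence on which the finitely many sums involved converge jointly. Extend the limit to a coupling of the full fields by independent conditional sampling. The bound and the independence of the copies are preserved. Since $L$ is arbitrary, $\Phi$ decouples. ∎

*Proof of Theorem B.* For the critical planar model, (H1) with $\Delta=1/8$ follows from the one-point asymptotics of Chelkak–Hongler–Izyurov [CHI]. The full-plane limit exists by [CGN1, Theorem 1.2 and Appendix A]. It is tempered by (10). It is self-similar because the convergence holds as the mesh tends to zero through all real values. So Theorem 8 applies.

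By [CGN2, Theorem 1.2], for a disc $A$ the symmetric variable $\Phi(1_A)$ satisfies
$$\log\mathbb P(\Phi(1_A)>t)\sim-ct^{16}.$$
It is an $L^2$ limit of variables $\Phi(\varphi)$. A non-constant finite sum of Wiener–Itô integrals has tails at least as heavy as Gaussian [J, Theorem 6.12]. Hence infinitely many kernels are non-zero. ∎

## 5. The Kesten–Spitzer process

Let $B$ be a two-sided Brownian motion with $B_0=0$. Let $L_I(x)$ be its local time at $x$ during a bounded interval $I$. Recall that $L_I$ is continuous and that $\|L_I\|_\infty$ has all moments. Let $W$ be an independent white noise on $\mathbb R$, called the scenery.

The Kesten–Spitzer process has increments $K(I)=W(L_I)$. Its derivative $\Phi$ is self-similar with $\Delta=1/4$ and has finite variance. For $g=(b,a)$, put
$$B^g_t=a^{-1/2}(B_{b+at}-B_b),\qquad W^g(f)=a^{-1/4}\,W\big(f((\cdot-B_b)/\sqrt a)\big).$$
The pair $(B^g,W^g)$ has the law of $(B,W)$, and it produces the field $\Phi^g$.

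We first recover the scenery from $\Phi$. We then show that a Dobrushin representation would force two independent sceneries to look alike. The strategy is inspired by Kalikow [K] and Benjamini–Kesten [BK].

**Lemma 9.** *For every even $\psi\in C_c^\infty(\mathbb R)$, the variable $W(\psi)$ is a.s. a measurable function of $\Phi$.*

*Proof.* **Step 1: intersections of ranges.** Let $I,J$ be disjoint compact intervals with dyadic endpoints. We show that $\Phi$ determines whether the ranges $B(I)$ and $B(J)$ meet.

For a large power of two $n$, split $I$ into intervals $I_i$ of length $1/n$, and put $f_i=n^{3/4}L_{I_i}$. Then $f_i\ge0$ and $\|f_i\|_1=n^{-1/4}$. The variables $\|f_i\|_2^2$ are independent copies of $\|L_{[0,1]}\|_2^2$. Call their mean $c$. Define
$$V_n(I)=n^{-3/4}\sum_i\big(n^{3/2}K(I_i)^2-c\big),\qquad A_I=n^{-3/4}\sum_if_i\otimes f_i .$$
Then $V_n(I)$ is a function of $\Phi$, and
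$$V_n(I)=I_2(A_I)+n^{-3/4}\sum_i(\|f_i\|_2^2-c).$$
Here multiple integrals are taken with respect to $W$, conditionally on $B$. The last term tends to $0$ in $L^4$.

We have the inequalities
$$\langle f_i,f\rangle^2\le\|f_i\|_1\int f_if^2,\qquad \langle f_i,f_j\rangle^2\le\tfrac12\langle f_i,f_j\rangle\big(\|f_i\|_2^2+\|f_j\|_2^2\big).$$
Summing them and using $\sum_if_i=n^{3/4}L_I$ gives
$$\|A_I\|_{op}\le n^{-1/4}\|L_I\|_\infty,\qquad\|A_I\|_{HS}^2\le\|L_I\|_\infty\,\frac1n\sum_i\|f_i\|_2^2 .\tag{11}$$
In particular, all moments of $\|A_I\|_{HS}$ and $I_2(A_I)$ are bounded in $n$.

By the product formula,
$$I_2(A_I)I_2(A_J)=I_4(A_I\otimes A_J)+4I_2(A_IA_J)+2\Lambda_n,\qquad\Lambda_n=\langle A_I,A_J\rangle_{HS}\geq0.$$
The second term tends to $0$ in $L^2$ by (11).

The first term is bounded in $L^2$ and tends weakly to $0$. To see this, pair it with $Y\,I_4(h_1\otimes\dots\otimes h_4)$, where $Y$ is a bounded function of $B$. The pairing is at most $C\,\mathbb E\|A_I\|_{op}\|A_J\|_{op}$, which tends to $0$.

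Let $\Lambda$ be a weak $L^2$ limit of a subsequence of $\Lambda_n$. Then $2\Lambda$ is a weak limit of the products $V_n(I)V_n(J)$. The subspace $L^2(\sigma(\Phi))$ is weakly closed, so $\Lambda$ is a function of $\Phi$.

If the two ranges are disjoint, every $\Lambda_n$ vanishes, and so does $\Lambda$. For the converse, let $H_n$ count the pairs $(i,j)$ for which $B(I_i)$ meets $B(J_j)$. The increment of $B$ across the gap between $I$ and $J$ has a bounded density and is independent of the other increments. Each pair therefore contributes with probability $O(n^{-1/2})$, and $\mathbb EH_n\le Cn^{3/2}$. By Cauchy–Schwarz,
$$\langle L_I,L_J\rangle\le\Lambda_n^{1/2}\,(n^{-3/2}H_n)^{1/2}.$$
With $D=\{\Lambda=0\}$, it follows that along the subsequence
$$\mathbb E[1_D\langle L_I,L_J\rangle]\le C\,(\mathbb E[1_D\Lambda_n])^{1/2}\to0.$$

Almost surely, if the ranges meet then their interiors overlap. The set $\{L_I>0\}$ is open and dense in $B(I)$, and likewise for $J$. So in that case $\langle L_I,L_J\rangle>0$. Thus a.s. the ranges meet if and only if $\Lambda>0$.

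**Step 2: the path up to sign.** Fix $s\ne t$. By Step 1 and continuity, $\Phi$ determines the later times at which $B$ visits the levels $B_s$ and $B_t$.

Condition on the path up to time $\max(s,t)$. The successive passage times between these two levels are then independent copies of $(B_s-B_t)^2T$, where $T$ is the Brownian hitting time of $1$. Their empirical distribution determines $|B_s-B_t|$. Since $B_0=0$, it follows that $\Phi$ determines $B$ up to a global sign.

**Step 3: the scenery.** By Step 2, $\Phi$ determines all the numbers $\langle L_I,L_J\rangle$. Because $\psi$ is even, it also determines $\langle L_I,\psi\rangle=\int_I\psi(B_t)\,dt$.

The functions $L_I$, for $I$ with dyadic endpoints, a.s. span a dense subspace of $L^2(\mathbb R)$. Indeed, if $f$ is orthogonal to all of them, then $f(B_t)=0$ for a.e. $t$. Hence $\int|f|L_I=0$ for all $I$, and $f=0$.

Enumerate these intervals, and let $\psi_m=\sum_jc_jL_{I^j}$ be the projection of $\psi$ on the span of the first $m$ local times. The coefficients $c_j$ can be chosen as functions of $\Phi$. So $W(\psi_m)=\sum_jc_jK(I^j)$ is a function of $\Phi$, and it converges to $W(\psi)$ in $L^2$. ∎

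Fix a smooth even $\psi$ of unit $L^2$ norm, supported in $\{1<|x|<2\}$. Record the scenery near a point $x$ by the sequence $w(x)=(w_k(x))_{k\ge1}$, where
$$w_k(x)=2^{k/2}\,W\big(\psi(2^k(\cdot-x))\big).$$
For fixed $x$ these are independent standard normals. For two sequences, put
$$d_n(y,y')=\frac1n\sum_{k\le n}\min(1,|y_k-y_k'|).$$

**Lemma 10.** *There is a $\delta>0$ with the following property. If $w^1,w^2$ come from independent sceneries, then a.s.*
$$\liminf_n d_n\big(w^1(x_1),w^2(x_2)\big)\ge\delta\qquad\text{for all }x_1,x_2\in\mathbb R.$$

*Proof.* Let $N$ be standard normal. For fixed $x_1,x_2$, Markov's inequality gives
$$\mathbb P(d_n<\delta)\le\Big(e\,\mathbb E\exp\big(-\min(1,\sqrt2|N|)/\delta\big)\Big)^n .$$
For small $\delta$ this is at most $100^{-n}$.

Fix $M$. There are $O(64^n)$ pairs of points in the grid $8^{-n}\mathbb Z\cap[-M,M]$. By Borel–Cantelli, a.s. for all large $n$ we have $d_n\ge\delta$ at all these pairs.

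The process $w_k(2^{-k}\cdot)$ is a smooth stationary Gaussian process whose law does not depend on $k$. Summing over unit intervals gives $\mathbb E\sup_{[-M,M]}|w_k'|^2\le C8^k$. So a.s. $\sup_{[-M,M]}|w_k'|\le4^k$ for all large $k$. Moving $x_1,x_2$ to the nearest grid points therefore changes $d_n$ by $O(2^{-n})$. Let $M\to\infty$. ∎

*Proof of Theorem C.* Suppose $\Phi=F(\xi)$ for a factor map $F$ of white noise $\xi$ on $\mathbb R$.

Let $\xi_1$ agree with $\xi$ on $(-\infty,0)$, and let $\xi_2$ agree with $\xi$ on $(0,\infty)$. Complete each with fresh noise on the other half-line. Then $\xi_1$ and $\xi_2$ are independent.

Using independent auxiliary randomness, sample pairs $(B,W)$, $(B^1,W^1)$ and $(B^2,W^2)$ from their conditional laws given the fields $F(\xi)$, $F(\xi_1)$ and $F(\xi_2)$. The sceneries $W^1$ and $W^2$ are independent.

By Lemma 9, $W(\psi)=u(\xi)$ for some measurable $u$. For $g=(t,4^{-k})$, equivariance gives a.s.
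$$u(\xi^g)=w_k(B_t),\qquad u(\xi_j^g)=w^j_k(B^j_t).$$
If $t<0$, the noises $\xi^g$ and $\xi_1^g$ agree on $(-\infty,4^k|t|)$. By (F1), $w_k(B_t)-w^1_k(B^1_t)\to0$ in probability as $k\to\infty$. The same holds for $t>0$ with index $2$. Consequently
$$\mathbb E\int_{-1}^0d_n\big(w(B_t),w^1(B^1_t)\big)\,dt+\mathbb E\int_0^1d_n\big(w(B_t),w^2(B^2_t)\big)\,dt\to0 .$$

Pass to a subsequence $n_j$ along which these expectations are summable. Almost surely, there are $\sigma$-compact sets $T_1\subset[-1,0]$ and $T_2\subset[0,1]$ of full measure on which the respective integrands tend to $0$ along $n_j$.

The local times $L_{[-1,0]}$ and $L_{[0,1]}$ are both positive in a neighbourhood of $0$. By the occupation formula, each of $B(T_1)$ and $B(T_2)$ contains almost every point of that neighbourhood. So $B_s=B_t$ for some $s\in T_1$ and $t\in T_2$. The triangle inequality gives
$$d_{n_j}\big(w^1(B^1_s),w^2(B^2_t)\big)\to0,$$
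which contradicts Lemma 10.

Thus $\Phi$ is not a factor of $\xi^{(1)}$. Theorem A gives both assertions. ∎

## 6. Proof of Theorem D

**Step 1: approximation by Dobrushin fields.** Take a real radial Schwartz function $\psi$ such that $\hat\psi$ is supported in an annulus and $\int_0^\infty\hat\psi(ap)^2\,da/a=1$ for $p\ne0$. Write $\psi^a=a^{-\nu}\psi(\cdot/a)$, and put
$$c_\varphi(b,a)=a^{\nu-\Delta}(\varphi*\psi^a)(b).$$
All moments of $\psi$ vanish, so $\|\varphi*\psi^a\|_1\le C_r\min(1,a^r)$ for every $r$. Since $\Delta>0$, the integral $\int|c_\varphi|\,dg$ is bounded by a Schwartz seminorm of $\varphi$. Also $c_{\varphi_h}(hg)=c_\varphi(g)$.

Calderón's formula holds in $L^2$ in the form
$$\Phi(\varphi)=\int_Gc_\varphi(g)\,\Phi(\psi_g)\,dg.\tag{12}$$
Indeed, the integral over $\epsilon<a<A$ equals $\Phi(\varphi*\eta^\epsilon)-\Phi(\varphi*\eta^A)$, where $\hat\eta(p)=\int_1^\infty\hat\psi(ap)^2\,da/a$. The first term tends to $\Phi(\varphi)$. The second has $L^2$ norm $O(A^{-\Delta})$.

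Use the tiling of §2.3 with parameter $n$ and the associated copies $\Phi_i$ of $\Phi$. Put
$$\Psi_n(\varphi)=\int_Gc_\varphi(g)\,\Phi_{i(g)}(\psi_g)\,dg .$$
This is a continuous linear map from Schwartz space into $L^2$. By Minlos' theorem it defines a random tempered distribution. By (4) it is a factor of $\Pi$, so it is a Dobrushin field by Theorem A.

The field $\Phi_{i(e)}$ has the law of $\Phi$. By (12),
$$\|\Psi_n(\varphi)-\Phi_{i(e)}(\varphi)\|_2\le2\|\Phi(\psi)\|_2\int_G|c_\varphi(g)|\;\mathbb P\big(i(g)\ne i(e)\big)^{1/2}dg.$$
This tends to $0$ by Lemma 3 and dominated convergence.

**Step 2: approximation by product kernels.** Write $s=p_1+\dots+p_n$. Let $\mathcal D_n$ be the real Hilbert space of kernels of order $n$ that satisfy (3) and
$$\|k\|^2=\int_{|s|\le1}|k|^2\,dp<\infty.$$
The symmetric kernels of a Dobrushin field satisfy $\sum_nn!\,\|k_n\|^2<\infty$. By homogeneity, $\int_{|s|\le r}|k|^2=r^{2\Delta}\|k\|^2$. Since $2\Delta<\nu$, this gives
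$$\int(1+|s|)^{-\nu}|k|^2\,dp\le C\|k\|^2,\tag{13}$$
with $C$ independent of $n$. We may therefore truncate the series (2) and approximate each remaining kernel in $\mathcal D_n$.

Consider the product kernels
$$\prod_{j=1}^nq_j(p_j),\qquad q_j(p)=|p|^{\Delta_j-\nu/2}\,\theta_j(p/|p|).\tag{14}$$
Here $\Delta_j>0$, $\sum_j\Delta_j=\Delta$, and each $\theta_j$ is bounded with $\theta_j(-z)=\overline{\theta_j(z)}$. These kernels belong to $\mathcal D_n$, because the convolution of the functions $|p|^{2\Delta_j-\nu}$ is a finite multiple of $|s|^{2\Delta-\nu}$.

We claim that they span a dense subspace. Let $k^0=\prod_j|p_j|^{\Delta/n-\nu/2}$, and let $m$ be the finite measure $|k^0|^21_{\{|s|\le1\}}\,dp$. For $k\in\mathcal D_n$, the ratio $k/k^0$ is homogeneous of degree $0$. So it is a function of the directions $z_j=p_j/|p_j|$ and of $y_j=\log(|p_j|/|p_n|)$, $j<n$.

If $k$ is orthogonal to all the kernels (14), then
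$$\int\overline{(k/k^0)}\;e^{t\cdot y}\prod_j\theta_j(z_j)\,dm=0$$
for all $t$ near $0$. By complex linearity this holds for arbitrary bounded $\theta_j$. Uniqueness of the Laplace transform gives $k=0$.

Together with Step 1, this produces fields $\Phi_m$ that satisfy assertion 1 and are finite sums of integrals with kernels (14).

**Step 3: the limit theorem.** For each product kernel occurring in $\Phi_m$, define the jointly stationary Gaussian fields
$$X_j(x)=\int_{|p|<1/n}e^{ix\cdot p}\,q_j(p)\,Z(dp),\qquad x\in\mathbb Z^\nu .$$
Let $Y(x)$ be the corresponding linear combination of the Wick products $:\!X_1(x)\cdots X_n(x)\!:$. It is a polynomial in finitely many such fields.

Apply Itô's formula for Wick products and rescale $Z$ by $N$. The sums (1) then have the same joint law as the variables obtained from $\Phi_m(\varphi)$ by replacing $\hat\varphi(s)$, in each integral of order $n$, with
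$$1\{\max_j|p_j|<N/n\}\;N^{-\nu}\sum_x\varphi(x/N)\,e^{ix\cdot s/N}.$$
By Poisson summation, the last factor equals $\sum_{l\in\mathbb Z^\nu}\hat\varphi(s+2\pi Nl)$. On $|s|\le N$ it is bounded by $C(1+|s|)^{-\nu}$, and it converges pointwise to $\hat\varphi(s)$. By (13) and dominated convergence, the integrals converge in $L^2$. This proves assertion 2. ∎

## References

[A] M. A. Arcones, Limit theorems for nonlinear functionals of a stationary Gaussian sequence of vectors, *Ann. Probab.* 22 (1994).

[AGS] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.

[AHL] T. Alcalde López, L. Heeney, M. Lis, The Ising magnetisation field and the Gaussian free field, arXiv:2602.05886.

[BK] I. Benjamini, H. Kesten, Distinguishing sceneries by observing the scenery along a random walk path, *J. Anal. Math.* 69 (1996).

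[BR] R. Burton, A. Rothstein, Isomorphism theorems in ergodic theory, technical report, Oregon State University, 1977.

[BT] S. Bai, M. S. Taqqu, Generalized Hermite processes, discrete chaos and limit theorems, arXiv:1309.3241.

[CGN1] F. Camia, C. Garban, C. M. Newman, Planar Ising magnetization field I, *Ann. Probab.* 43 (2015).

[CGN2] F. Camia, C. Garban, C. M. Newman, Planar Ising magnetization field II, arXiv:1307.3926.

[CHI] D. Chelkak, C. Hongler, K. Izyurov, Conformal invariance of spin correlations in the planar Ising model, *Ann. of Math.* 181 (2015).

[D] R. L. Dobrushin, Gaussian and their subordinated self-similar random generalized fields, *Ann. Probab.* 7 (1979).

[DM] R. L. Dobrushin, P. Major, Non-central limit theorems for non-linear functionals of Gaussian fields, *Z. Wahrsch. Verw. Gebiete* 50 (1979).

[DRZ] M.-C. Düker, M. D. Ruiz-Medina, P. Zoubouloglou, A Dobrushin–Major–Taqqu theorem for Hilbert space-valued random variables, arXiv:2611.06011.

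[J] S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.

[K] S. Kalikow, $T,T^{-1}$ transformation is not loosely Bernoulli, *Ann. of Math.* 115 (1982).

[KP] J. Kim, D. Pollard, Cube root asymptotics, *Ann. Statist.* 18 (1990).

[KS] H. Kesten, F. Spitzer, A limit theorem related to a new class of self similar processes, *Z. Wahrsch. Verw. Gebiete* 50 (1979).

[LNP] M. Ledoux, I. Nourdin, G. Peccati, Stein's method, logarithmic Sobolev and transport inequalities, *Geom. Funct. Anal.* 25 (2015).

[M1] P. Major, *Multiple Wiener–Itô Integrals*, Lecture Notes in Math. 849, Springer, 1981; 2nd ed. 2014.

[M2] P. Major, Limit theorems for non-linear functionals of stationary Gaussian random fields, arXiv:1708.03313.

[M3] P. Major, Non-central limit theorem for non-linear functionals of vector valued Gaussian stationary random fields, arXiv preprint, 2019.

[MO] T. Mori, H. Oodaira, The law of the iterated logarithm for self-similar processes represented by multiple Wiener integrals, *Probab. Theory Related Fields* 71 (1986).

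[OW] D. Ornstein, B. Weiss, Entropy and isomorphism theorems for actions of amenable groups, *J. Anal. Math.* 48 (1987).

[Sh] P. Shields, Almost block independence, *Z. Wahrsch. Verw. Gebiete* 49 (1979).

[SN] M. V. Sánchez de Naranjo, Non-central limit theorems for non-linear functionals of $k$ Gaussian fields, *J. Multivariate Anal.* 44 (1993).

[T] M. S. Taqqu, Convergence of integrated processes of arbitrary Hermite rank, *Z. Wahrsch. Verw. Gebiete* 50 (1979).
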